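\documentclass[12pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{propos}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{exa}[teo]{Example}
\newtheorem{rem}[teo]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\rd}{\mathrm{red}}

\title{Powers of Coxeter elements and Perron numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number of elements, and of reduced expressions, of a given length in a Coxeter group of finite rank. We prove that the growth rate of such a group is a Perron number whenever it is larger than one. This settles, in every dimension, the conjecture of Kellerhals and Perren on the growth rates of hyperbolic Coxeter groups. Both counts are controlled by the occurrences of one pattern, a long power of a Coxeter element.
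\end{abstract}

\section{Introduction}

Counting the elements of a Coxeter group by length is an old problem, which first arose in computing the orders of finite groups of Lie type. In 1968 Steinberg \cite{St} gave a formula showing that the generating series is rational in finite rank. The exponential growth rate is therefore an algebraic integer, and one may ask which algebraic integers occur. For reflection groups of compact hyperbolic polygons and three-dimensional polyhedra, Cannon and Wagreich \cite{CW} and Parry \cite{Pa} found Salem numbers and quadratic units. For non-compact polygons of finite area, Floyd \cite{Fl} found Pisot numbers. All of these belong to the following class.

\begin{defi}
A \emph{Perron number} is a real algebraic integer $\omega>1$ all of whose other Galois conjugates have absolute value smaller than $\omega$.
\end{defi}

In 2011 Kellerhals and Perren \cite{KP} made a conjecture on the poles of the growth series of hyperbolic Coxeter groups. Its consequence that \emph{the growth rate of a hyperbolic Coxeter group is a Perron number} is usually quoted under their names, and it is this statement that concerns us. The case of dimension three was completed by Yukita \cite{Yu}. Kolpakov and Talambutsa proved it for abstract Coxeter groups which are right-angled \cite{KT1}, or whose graph has a spanning tree with all labels $\infty$ \cite{KT2}. Bredon and Yukita \cite{BY} treated several families with two-dimensional Davis complex. As far as we know, only particular families had been settled in dimensions four and higher.

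Let $(W,S)$ be a Coxeter system with $S$ finite, Coxeter matrix $(m_{st})$ and length function $\ell$. We study two sequences.
\begin{itemize}
\item The number $a_m$ of elements of length $m$, with \emph{growth rate} $\omega=\omega(W)=\limsup a_m^{1/m}$.
\item The number $r_m$ of reduced words of length $m$, with \emph{geodesic growth rate} $\omega_\rd=\limsup r_m^{1/m}$.
\end{itemize}
For irreducible $W$ one has $\omega>1$ exactly when $W$ is neither finite nor affine \cite{dlH}. Our first results are the following.

\begin{thmx}\label{A}
If $\omega(W)>1$, then $\omega(W)$ is a Perron number. In particular, this holds for the reflection group of every hyperbolic Coxeter polyhedron of finite volume, in any dimension.
\end{thmx}

\begin{thmx}\label{B}
Suppose that $W$ is irreducible and $\omega>1$. There are constants $C,C'>0$ and $0<\theta<1$ such that
\begin{equation}\label{eq:asymp}
a_m=C\,\omega^m\bigl(1+O(\theta^m)\bigr)\qquad\mbox{and}\qquad r_m=C'\,\omega_\rd^{\,m}\bigl(1+O(\theta^m)\bigr).
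\end{equation}
Both $\omega$ and $\omega_\rd$ are Perron numbers. Moreover $\omega_\rd>\omega$, unless $m_{st}=\infty$ for all $s\neq t$.
\end{thmx}

The method also counts the elements that avoid a pattern. We say that $w$ \emph{contains} $v$ if $w=xvy$ with $\ell(w)=\ell(x)+\ell(v)+\ell(y)$, and that $w$ \emph{avoids} $v$ otherwise.

\begin{thmx}\label{C}
Suppose that $W$ is irreducible and $\omega>1$. For every $v\in W$ there is $\eta<\omega$ such that the number of $v$-avoiding elements of length $m$ is $O(\eta^m)$.
\end{thmx}

Terragni \cite{Te} proved that the growth rate does not decrease when one adds generators or increases labels. Theorem \ref{C} makes this strict.

\begin{thmx}\label{D}
Let $(W',S')$ be irreducible of finite rank with $\omega(W')>1$. Suppose that $S\subseteq S'$ and $m_{st}\leq m'_{st}$ for all $s,t\in S$, and that the two Coxeter matrices are different. Then $\omega(W)<\omega(W')$.
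\end{thmx}

The pattern used in the proofs adapts one from the work of Al Harbat, Gonz\'alez and Plaza \cite{AGP} on quotients of the Temperley--Lieb algebra of type $\tilde C$. They enumerate a class of fully commutative elements containing the pattern $IJI$, where $IJ$ is a Coxeter element. Two properties of the pattern make their count possible. It is rigid, in that its repeated occurrences merge into a single block $(IJ)^kI$ \cite[\S4]{AGP}. And once an occurrence is fixed, the parts on its left and on its right can be chosen independently \cite[\S7]{AGP}.

Our first ingredient is that, when $W$ is irreducible and $\omega>1$, a long power of a Coxeter element has analogous properties in the whole group (Propositions \ref{independence} and \ref{rigidity}). Moreover, a single letter can be inserted in such a power without destroying reducedness, and this rules out periodicity. The second ingredient is a weighting of reduced words under which each element has total weight one. It lets us count elements and words on the same finite graph.

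Some parts of the argument have predecessors. Deducing the Perron property from the primitivity of an automaton is the method of \cite{KT1,KT2}, where Theorem \ref{B} has counterparts for the classes mentioned above. Strong connectivity of the cone type automaton of Fuchsian Coxeter groups was studied in \cite{GMP}. Proposition \ref{separation} is a combinatorial form of the theorem of Caprace and Fujiwara \cite{CF} that Coxeter elements have rank one. We give an elementary proof, whose use of two crossing families of walls is in the spirit of Krammer \cite{Kr} and Caprace \cite{Ca}. Finally, for groups with contracting elements Yang \cite{Ya} proved that $a_m/\omega^m$ stays between two positive constants, together with a coarse version of Theorem \ref{C}; see \cite{CG} for contracting elements in Coxeter groups. Such bounds allow $a_m/\omega^m$ to oscillate, so they do not give Theorem \ref{A}.

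The paper is organized as follows. Section \ref{sec:def} fixes the notation. In Section \ref{sec:axial} we study the walls crossed by the powers of a Coxeter element. In Section \ref{sec:marker} we introduce the marker and the graph of cone types. Section \ref{sec:PF} contains the matrix arguments. Theorems \ref{A} and \ref{B} are proved in Section \ref{sec:enum}, and Theorems \ref{C} and \ref{D} in Section \ref{sec:avoid}.

\section{Definition of walls and cone types}\label{sec:def}

This section collects the notions and the known results that we use. General references are \cite{BB,Hu}.

Let $V$ be the real vector space with basis $\{\alpha_s\mid s\in S\}$ and bilinear form $B(\alpha_s,\alpha_t)=-\cos(\pi/m_{st})$. Let $\Rad$ be the radical of $B$, and $\Phi$ the root system. The reflection in a root $\alpha$ is $\sigma_\alpha(v)=v-2B(v,\alpha)\alpha$, so $W$ fixes $\Rad$ pointwise. The coordinates of a root are all nonnegative or all nonpositive, and we write $\alpha>0$ or $\alpha<0$ accordingly.

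\begin{defi}
The \emph{half-space} of $\alpha\in\Phi$ is $H_\alpha=\{w\in W\mid w^{-1}\alpha<0\}$. Its complement is $H_{-\alpha}$. The \emph{wall} of $\alpha$ is the pair $\{\alpha,-\alpha\}$. It \emph{separates} $x$ from $y$ if exactly one of them lies in $H_\alpha$. Two roots $\alpha,\beta$ \emph{cross} if the four sets $H_{\pm\alpha}\cap H_{\pm\beta}$ are nonempty.
\end{defi}

We have $xH_\alpha=H_{x\alpha}$, and exactly $\ell(x^{-1}y)$ walls separate $x$ from $y$. For $s\in S$, the wall between $x$ and $xs$ is that of $x\alpha_s$, and $xs\in H_{x\alpha_s}$. A word is reduced if and only if the sequence of its partial products passes through no wall twice.

\begin{defi}
A product $x_1\cdots x_k$ is \emph{reduced} if its length is $\sum_i\ell(x_i)$. If $w=xy$ is reduced, then $x$ is a \emph{prefix} of $w$. The \emph{cone type} of $w$ is
\[
T(w)=\{y\in W\mid wy\mbox{ is a reduced product}\}.
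\]
\end{defi}

Thus $x$ is a prefix of $w$ if and only if every wall separating $1$ from $x$ also separates $1$ from $w$. The right descents of $w$ are the elements of $S\setminus T(w)$.

\begin{teo}\label{known}
The following statements hold.
\begin{enumerate}
\item {\rm \cite{BH}, \cite[\S4.7]{BB}.} For roots $\alpha,\beta$ we have $B(\alpha,\beta)\geq1$ if and only if one of $H_\alpha$, $H_\beta$ contains the other.
\item {\rm \cite[Proposition 4.5.5]{BB}.} The set $\KK=\{B(\alpha,\beta)\mid\alpha,\beta\in\Phi\}\cap(-1,1)$ is finite.
\item {\rm \cite{BH}, \cite[\S4.8]{BB}.} There are finitely many cone types.
\item {\rm \cite[\S\S2.6, 6.3, 6.5]{Hu}.} Let $W$ be irreducible. Every proper $W$-stable subspace of $V$ lies in $\Rad$. If $\Rad$ contains a nonzero vector with nonnegative coordinates, then $W$ is affine.
\item {\rm \cite{Sp}.} Let $W$ be irreducible and infinite, and let $s_1,\dots,s_n$ be the elements of $S$ in any order. Then every power of the word $s_1\cdots s_n$ is reduced.
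\end{enumerate}
\end{teo}

Part (1) is the dominance criterion, usually stated for positive roots. The general case reduces to that one by translating and, if necessary, changing both signs.

\begin{lem}\label{elementary}
\begin{enumerate}
\item Two roots $\alpha,\beta$ cross if and only if $|B(\alpha,\beta)|<1$.
\item If $H_\alpha\subseteq H_\beta\subseteq H_\gamma$ and $\mu$ crosses $\alpha$ and $\gamma$, then $\mu$ crosses $\beta$.
\item Let $xy$ be a reduced product and let $s\in S$ satisfy $\ell(xs)>\ell(x)$ and $\ell(sy)>\ell(y)$. Then $xsy$ is a reduced product.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), apply Theorem \ref{known}(1) to $\alpha,\beta$ and to $\alpha,-\beta$. For (2), note that $H_{\pm\mu}\cap H_\beta\supseteq H_{\pm\mu}\cap H_\alpha$ and $H_{\pm\mu}\cap H_{-\beta}\supseteq H_{\pm\mu}\cap H_{-\gamma}$. In (3), the root $\beta=x\alpha_s$ is positive, and so is $(xy)^{-1}\beta=y^{-1}\alpha_s$. Hence $xsy=\sigma_\beta xy$ is longer than $xy$.
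\end{proof}

We also need the Skolem--Mahler--Lech theorem \cite{Le}, in the following form. If $g$ is an invertible linear map of $V$, $v,v'\in V$ and $\kappa\in\mathbb{R}$, then $\{j\in\Z\mid B(v,g^jv')=\kappa\}$ is the union of a finite set and finitely many residue classes.

\section{Axial roots and the separation of walls}\label{sec:axial}

From now on, unless we say otherwise, \emph{$W$ is irreducible and $\omega>1$}. Finite and affine groups have polynomial growth, so $W$ is neither. The aim of this section is to show that a wall can cross only a bounded stretch of the walls met by the powers of a Coxeter element.

Write $S=\{s_1,\dots,s_n\}$ and $c=s_1\cdots s_n$, and extend the indices to $\Z$ by $s_{k+n}=s_k$. Define $c_k\in W$ for $k\in\Z$ by $c_0=1$ and $c_k=c_{k-1}s_k$. Then $c_{nj}=c^j$.

\begin{defi}
The \emph{axial roots} are $\gamma_k=c_{k-1}\alpha_{s_k}$, for $k\in\Z$. Their walls are called \emph{axial}. We put $H_k=H_{\gamma_k}$.
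\end{defi}

We have $\gamma_{k+n}=c\gamma_k$. The roots $\gamma_1,\dots,\gamma_n$ form a basis of $V$, by triangularity, and their reflections generate $W$. By Theorem \ref{known}(5), the axial walls are pairwise distinct and
\begin{equation}\label{eq:sides}
c_j\in H_k\iff j\geq k.
\end{equation}
It follows that $H_k$ and the complement of $H_l$ are never comparable. So for $k<l$ there are only two possibilities: $\gamma_k$ and $\gamma_l$ cross, or $H_l\subset H_k$.

\begin{lem}\label{noperiodic}
For $\beta\in\Phi$ and $p\geq1$ we have $c^p\beta-\beta\notin\Rad$.
\end{lem}

\begin{proof}
Suppose that $\delta=c^p\beta-\beta\in\Rad$. Then $\beta+m\delta=c^{pm}\beta$ is a root for all $m$. Taking $m$ large shows that the coordinates of $\delta$ all have the same weak sign. By Theorem \ref{known}(4), $\delta=0$.

The sign of $c^{-j}\beta$ is now periodic in $j$. The sequence $(c_k)$ passes through the wall of $\beta$ at most once, so this sign is constant. Hence $v=\beta+c\beta+\dots+c^{p-1}\beta$ is nonzero, its coordinates have the same weak sign, and $cv=v$. Since $s_i$ can change only the coordinate of $\alpha_{s_i}$, each $s_i$ fixes $v$. Thus $v\in\Rad$, against Theorem \ref{known}(4).
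\end{proof}

\begin{lem}\label{nested}
There is $K_0\geq1$ such that $H_l\subset H_k$ whenever $l-k\geq K_0$.
\end{lem}

\begin{proof}
Apply the Skolem--Mahler--Lech theorem to the sequences $j\mapsto B(\gamma_k,c^j\gamma_l)$, for $1\leq k,l\leq n$, and to the finitely many values $\kappa\in\KK$. We obtain a power $g=c^p$, with $p\geq1$, such that for any two axial roots $\gamma,\gamma'$ exactly one of the following holds.
\begin{itemize}
\item[(a)] The sequence $i\mapsto B(\gamma,g^i\gamma')$, $i\in\Z$, is constant with value in $(-1,1)$.
\item[(b)] We have $H_{g^i\gamma'}\subset H_\gamma\subset H_{g^{-i}\gamma'}$ for all large $i$.
\end{itemize}
Write $\gamma\sim\gamma'$ in case (b). This relation is reflexive because $B(\gamma,\gamma)=1$. It is symmetric and transitive because $g$ preserves inclusions of half-spaces. The axial roots form finitely many orbits under $g$, so it suffices to show that there is a single equivalence class.

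Suppose that there are several. If one class were orthogonal to all the others, its span would be $W$-stable. It contains a root, so it would be $V$ by Theorem \ref{known}(4), and the other axial roots would lie in $\Rad$. This is absurd. Hence there are axial roots $\gamma\not\sim\gamma'$ such that
\[
B(\gamma,g^i\gamma')=\kappa\quad\mbox{for all }i\in\Z,\qquad 0<|\kappa|<1.
\]
Put $\theta_j=B(\gamma,g^j\gamma)$, so that $\theta_{-j}=\theta_j$.

\medskip\noindent\textbf{Step 1.} \emph{There is $q\geq1$ such that $\theta_j=1$ for all multiples $j$ of $q$.}
Consider the pairwise distinct roots $\beta_i=\sigma_\gamma(g^i\gamma')=g^i\gamma'-2\kappa\gamma$. They satisfy
\[
B(\beta_i,\gamma)=-\kappa\qquad\mbox{and}\qquad B(\beta_i,g^{j}\gamma)=B(\beta_i,g^{-j}\gamma)=\kappa(1-2\theta_j).
\]
Fix $j$ so large that $H_{g^j\gamma}\subset H_\gamma\subset H_{g^{-j}\gamma}$, and suppose that $\varepsilon\kappa(1-2\theta_j)\geq1$ for some sign $\varepsilon$. Then $H_{\varepsilon\beta_i}$ is comparable with $H_{g^j\gamma}$ and with $H_{g^{-j}\gamma}$. It is not comparable with $H_\gamma$, since $\beta_i$ crosses $\gamma$. This forces
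\[
H_{g^j\gamma}\subset H_{\varepsilon\beta_i}\subset H_{g^{-j}\gamma}\qquad\mbox{for all }i.
\]
So infinitely many walls separate an element of $H_{g^j\gamma}$ from an element outside $H_{g^{-j}\gamma}$, which is impossible.

Therefore $\kappa(1-2\theta_j)\in\KK$ for all large $j$, and $\theta_j$ takes finitely many values. The characteristic polynomial of $g$ gives a linear recurrence of order $n$ for $(\theta_j)$, which can be run in both directions. Some block of $n$ consecutive values repeats, so the sequence is periodic on $\Z$. As $\theta_0=1$, the claim follows.

\medskip\noindent\textbf{Step 2.} \emph{A contradiction with Lemma \ref{noperiodic}.}
Let $j$ be a positive multiple of $q$ and put $\gamma_\pm=g^{\pm j}\gamma$. Take $j$ so large that $H_{\gamma_+}\subset H_k\subset H_{\gamma_-}$ for all $k\in\{1,\dots,n\}$ with $\gamma_k\sim\gamma$. Since $B(\gamma_+,\gamma_-)=\theta_{2j}=1$, the vector $\delta=\gamma_+-\gamma_-$ is orthogonal to both $\gamma_+$ and $\gamma_-$. A direct computation gives $\sigma_{\gamma_-}\sigma_{\gamma_+}\gamma'=\gamma'-2\kappa\delta$. Iterating, we see that $\gamma'-2m\kappa\delta$ is a root for each $m\geq0$. Its product with $\gamma_\pm$ is $\kappa$, so it crosses both.

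Let $1\leq k\leq n$. If $\gamma_k\sim\gamma$, then Lemma \ref{elementary} yields $|B(\gamma'-2m\kappa\delta,\gamma_k)|<1$ for all $m\geq0$, whence $B(\delta,\gamma_k)=0$. If $\gamma_k\not\sim\gamma$, then $B(\delta,\gamma_k)=0$ by (a). So $\delta=c^{2pj}\gamma_--\gamma_-$ lies in $\Rad$, contrary to Lemma \ref{noperiodic}.
\end{proof}

\begin{propos}\label{separation}
There is $K\geq1$ such that, whenever $l-k\geq K$, we have $H_l\subset H_k$ and no root crosses both $\gamma_k$ and $\gamma_l$.
\end{propos}

\begin{proof}
Take $K=2K_0+n(|\KK|^n+2)$, and suppose that $\beta$ crosses $\gamma_k$ and $\gamma_l$ with $l-k\geq K$. By Lemmas \ref{nested} and \ref{elementary}(2), $\beta$ crosses every $\gamma_j$ with $k+K_0\leq j\leq l-K_0$. Hence the vector
\[
\bigl(B(c^{-i}\beta,\gamma_1),\dots,B(c^{-i}\beta,\gamma_n)\bigr)=\bigl(B(\beta,\gamma_{in+1}),\dots,B(\beta,\gamma_{in+n})\bigr)
\]
lies in $\KK^n$ for more than $|\KK|^n$ values of $i$. Two of these vectors coincide, say for $i\neq i'$. Then $c^{-i}\beta-c^{-i'}\beta\in\Rad$, contrary to Lemma \ref{noperiodic}.
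\end{proof}

\begin{lem}\label{nonaxial}
Some wall is not axial.
\end{lem}

\begin{proof}
Suppose that all walls are axial. Then $z\in W$ is determined by the set $E(z)=\{k\in\Z\mid z\in H_k\}$, and this set differs from $E(1)=\{k\leq0\}$ in exactly $\ell(z)$ elements. Let $m=\max E(z)$. By Proposition \ref{separation}, $E(z)$ contains every $k\leq m-K$. Hence $|m|\leq\ell(z)+K$, and there are at most $2^K$ possibilities for $E(z)$ once $m$ is given. So $W$ has linear growth, whereas $\omega>1$.
\end{proof}

\section{The marker and the graph of cone types}\label{sec:marker}

In this section we translate Proposition \ref{separation} into statements about patterns. We then use them to describe the graph that recognizes reduced words.

\begin{defi}
Fix $N$ such that $L=nN$ is larger than $K$. The element $u=c^N$, of length $L$, is the \emph{marker}.
\end{defi}

The first result says that the two sides of the marker are independent.

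\begin{propos}\label{independence}
If $xu$ and $uy$ are reduced products, then so is $xuy$. Equivalently, $T(xu)=T(u)$ whenever $xu$ is a reduced product.
\end{propos}

\begin{proof}
The walls separating $1$ from $u$ are those of $\gamma_1,\dots,\gamma_L$. The hypotheses say that $x^{-1}\notin H_k$ and $uy\in H_k$ for $1\leq k\leq L$. Suppose that $xuy$ is not reduced. Then some wall separates $x^{-1}$ from $1$ and $u$ from $uy$, but not $1$ from $u$. Choose its root $\beta$ so that $x^{-1},uy\in H_\beta$ and $1,u\notin H_\beta$. For $1\leq k\leq L$, the elements $1,u,x^{-1},uy$ lie in the four different sets $H_{\pm\beta}\cap H_{\pm\gamma_k}$. So $\beta$ crosses both $\gamma_1$ and $\gamma_L$, contrary to Proposition \ref{separation}.
\end{proof}

The second result is the rigidity of the marker.

\begin{propos}\label{rigidity}
Suppose that $u^3$ is a prefix of $w$. Then $u$ is a prefix of every prefix $z$ of $w$ with $\ell(z)>3L$.
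\end{propos}

\begin{proof}
Since $\ell(z)>3L$, some wall separates $1$ from $z$ but not $1$ from $u^3$. Choose its root $\beta$ so that $1,u^3\notin H_\beta$ and $z\in H_\beta$. Then $w\in H_\beta$ as well. If $u$ is not a prefix of $z$, then $z\notin H_k$ for some $1\leq k\leq L$. Let $l\in\{L+K,L+2K\}$. We have $z\notin H_l$, because $H_l\subset H_k$. We also have $1\notin H_l$ and $u^3,w\in H_l$, because $1\leq l\leq3L$. The elements $1,u^3,z,w$ therefore show that $\beta$ crosses $\gamma_l$ for both values of $l$. This contradicts Proposition \ref{separation}.
\end{proof}

\begin{lem}\label{extension}
\begin{enumerate}
\item For each $x\in W$ there is $y\in W$ such that $xyu^3$ is a reduced product.
\item There is a finite set $X\subset W$ such that, for each $y\in W$, the product $u^3xy$ is reduced for some $x\in X$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $x_0=x$, and for $k\geq1$ let $x_k$ be the longer of $x_{k-1}$ and $x_{k-1}s_k$. The lifting property of the Bruhat order gives $c_k\leq x_k$, by induction on $k$. Hence $\ell(x_k)\geq k$, so $x_k=x_{k-1}$ happens for at most $\ell(x)$ values of $k$. After the last of them every letter is appended. This proves (1).

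The same argument applies to the Coxeter element $c^{-1}$. So for each $y$ there is $x$ such that $y^{-1}x^{-1}u^{-3}$ is a reduced product. This condition involves $y$ only through $T(y^{-1})$, and (2) follows from Theorem \ref{known}(3).
\end{proof}

\begin{defi}
The \emph{graph of cone types} $\Gamma$ has the cone types as vertices. For $s\in S\cap T(w)$ it has an edge labelled $s$ from $T(w)$ to $T(ws)$. We denote by $\CC$ the set of vertices that can be reached from $T(u)$.
\end{defi}

The graph is well defined, since $T(ws)$ consists of the $y$ such that $sy$ is a reduced product lying in $T(w)$. It is finite. The labels of the paths starting at $T(w)$ are the reduced words of the elements of $T(w)$. In particular, paths starting at $T(1)$ are the same as reduced words, and every vertex can be reached from $T(1)$. No edge leaves $\CC$.

\begin{teo}\label{primitive}
The vertex $T(u)$ can be reached from every vertex of $\Gamma$, and it lies on two closed paths whose lengths differ by one. Thus $\CC$ is strongly connected and aperiodic.
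\end{teo}

\begin{proof}
The first assertion follows from Lemma \ref{extension}(1) and Proposition \ref{independence}.

By Lemma \ref{nonaxial}, some element is separated from $1$ by a non-axial wall. Take a shortest such element and write it as a reduced product $zs$ with $s\in S$. Then all the walls separating $1$ from $z$ are axial, and the wall between $z$ and $zs$ is not. Choose $M\geq1$ so large that the walls separating $1$ from $z$ all separate $c^{-M}$ from $c^M$. Then so do the walls separating $c^{-M}$ from $z$. Hence, with
\[
x=c^Mz\qquad\mbox{and}\qquad y=z^{-1}c^M,
\]
the product $xy=c^{2M}$ is reduced. So is $uxyu=c^{2M+2N}$.

All the walls separating $z$ from a power of $c$ are axial, so the wall between $z$ and $zs$ is not among them. For the powers $c^{-M-N}$ and $c^{M+N}$ this says that $\ell(uxs)>\ell(ux)$ and $\ell(syu)>\ell(yu)$. By Lemma \ref{elementary}(3), the product $uxsyu$ is reduced. Therefore reduced words for $xyu$ and for $xsyu$ label paths starting at $T(u)$. Both paths end at $T(u)$ by Proposition \ref{independence}, and their lengths differ by one.
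\end{proof}

\section{Perron--Frobenius combinatorics}\label{sec:PF}

The purpose of this section is to express $a_m$ and $r_m$ through matrices attached to $\Gamma$, and to reduce Theorem \ref{B} to an upper bound. For the Perron--Frobenius theorem we refer to \cite{Se}.

\begin{defi}
A \emph{weighting} assigns a positive rational number to each edge of $\Gamma$. The weight of a path is the product of the weights of its edges. The \emph{matrix} $A$ of the weighting has as entry $A_{T,T'}$ the total weight of the edges from $T$ to $T'$. We write $A_\CC$ and $A_{\mathrm{out}}$ for the principal submatrices indexed by $\CC$ and by its complement.
\end{defi}

We use two weightings. In the \emph{word weighting} every edge has weight $1$. In the \emph{element weighting} an edge ending at $T$ has weight $1/|S\setminus T|$. The denominator is positive, since the label of the edge lies in $S\setminus T$.

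\begin{lem}\label{weights}
In the element weighting, the reduced words of any $w\in W$, seen as paths starting at $T(1)$, have total weight $1$.
\end{lem}

\begin{proof}
Let $w\neq1$ have $d$ right descents. By induction on the length, for each descent $s$ the reduced words of $w$ ending in $s$ have total weight $1/d$.
\end{proof}

For any weighting, let $f_m$ be the total weight of the paths of length $m$ starting at $T(1)$. Thus $f_m=r_m$ for the word weighting and $f_m=a_m$ for the element weighting. By Theorem \ref{primitive}, the matrix $A_\CC$ is primitive. Let $\rho>0$ be its spectral radius.

\begin{lem}\label{PF}
Suppose that $f_m=O(\rho^m)$. Then the spectral radius of $A_{\mathrm{out}}$ is smaller than $\rho$, and $f_m=C\rho^m(1+O(\theta^m))$ for some $C>0$ and $0<\theta<1$.
\end{lem}

\begin{proof}
For a vertex $T$, put $G_T(t)=\sum_m(A^m)_{T,T}\,t^m$. Suppose that the strongly connected component of $T$ has spectral radius $\mu\geq\rho$. By the Perron--Frobenius theorem, $G_T$ has a pole at $1/\mu$. Hence, for some $\varepsilon>0$,
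\begin{equation}\label{eq:pole}
G_T(t)\geq\frac{\varepsilon}{1-\rho t}\qquad\mbox{for $t<1/\rho$ close to $1/\rho$},
\end{equation}
where the value $+\infty$ is allowed. This applies to $T(u)$.

Suppose that it also applies to some $T\notin\CC$. Fix a path $P_0$ from $T(1)$ to $T$ and a shortest path $P_1$ from $T$ to $T(u)$. Consider the paths $P_0Q_0P_1Q_1$, where $Q_0$ is closed at $T$ and $Q_1$ is closed at $T(u)$. Such a path determines $Q_0$ and $Q_1$, because $Q_0$ ends at its last visit to $T$. By \eqref{eq:pole}, the series $\sum f_mt^m$ is then at least a positive constant times $(1-\rho t)^{-2}$ as $t$ increases to $1/\rho$. This contradicts $f_m=O(\rho^m)$, and proves the first assertion.

The matrix $A$ is block triangular with diagonal blocks $A_{\mathrm{out}}$ and $A_\CC$. So $\rho$ is a simple eigenvalue of $A$, and all other eigenvalues have smaller absolute value. Hence $f_m=C\rho^m+O((\theta\rho)^m)$ with $0<\theta<1$. Finally, $f_{m+L}$ is at least a positive constant times $(A_\CC^m)_{T(u),T(u)}$, and by primitivity this entry is asymptotic to a positive multiple of $\rho^m$. Thus $C>0$.
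\end{proof}

\begin{lem}\label{perron}
Let $(f_m)$ be a sequence of integers whose generating series is rational. If $f_m=C\rho^m(1+O(\theta^m))$ with $C>0$, $\rho>1$ and $0<\theta<1$, then $\rho$ is a Perron number.
\end{lem}

\begin{proof}
By Fatou's lemma on rational series with integer coefficients \cite{Fa}, the series equals $P/Q$ with $P,Q\in\Z[t]$ coprime and $Q(0)=1$. Its only pole in the disc $|t|<1/(\theta\rho)$ is $1/\rho$. So $\rho$ is a root of the monic integer polynomial $t^{\deg Q}Q(1/t)$, all of whose other roots have absolute value at most $\theta\rho$.
\end{proof}

\section{Enumeration of elements and reduced expressions}\label{sec:enum}

We now prove Theorems \ref{A} and \ref{B}. What remains is to check the hypothesis of Lemma \ref{PF}.

\begin{lem}\label{upper}
We have $f_m=O(\rho^m)$ for the word weighting and for the element weighting.
\end{lem}

\begin{proof}
Call a path starting at $T(1)$ \emph{early} if it is in $\CC$ after $3L+1$ steps. There are finitely many choices for these steps, and afterwards the path stays in $\CC$. So the early paths of length $m$ have total weight $e_m=O(\rho^m)$.

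If $u^3$ is a prefix of $w$ and $\ell(w)>3L$, then every reduced word of $w$ is early. Indeed, its first $3L+1$ letters represent a prefix $z$ of $w$. By Proposition \ref{rigidity}, $u$ is a prefix of $z$, and hence $T(z)\in\CC$.

Let $X$ be as in Lemma \ref{extension}(2), and let $m\geq1$. We claim that
\begin{equation}\label{eq:upper}
f_m\leq\sum_{x\in X}e_{m+3L+\ell(x)},
\end{equation}
which gives the lemma.

\medskip\noindent\textbf{Case A} (word weighting). Fix a reduced word for each $u^3x$, with $x\in X$. Every reduced word of length $m$ can be appended to one of these to give a reduced word. The result is early, and for fixed $x$ it determines the appended word.

\medskip\noindent\textbf{Case B} (element weighting). For fixed $x$, the map $y\mapsto u^3xy$ is injective. If $\ell(y)=m$ and this product is reduced, then all the reduced words of $u^3xy$ are early. By Lemma \ref{weights} they contribute exactly $1$ to $e_{m+3L+\ell(x)}$. Every $y$ of length $m$ is counted for some $x$.
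\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Lemmas \ref{PF} and \ref{upper} give \eqref{eq:asymp}. They also show that $\omega$ and $\omega_\rd$ are the spectral radii of $A_\CC$ for the element weighting and for the word weighting, respectively. Both generating series are rational, since they are sums of entries of $(1-tA)^{-1}$. As $\omega_\rd\geq\omega>1$, Lemma \ref{perron} shows that both numbers are Perron.

Suppose that $m_{st}<\infty$ for some $s\neq t$, and let $v$ be the longest element of $\langle s,t\rangle$. Choose $x$ such that $u^3xv$ is a reduced product. This element has at least two right descents. So $\CC$ contains an edge whose element weight is at most $1/2$. The matrix $A_\CC$ of the element weighting is thus entrywise at most that of the word weighting, and different from it. The latter is irreducible, so $\omega<\omega_\rd$ by the Perron--Frobenius theorem.
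\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Here $W$ may be reducible. Its growth series is the product of those of its irreducible components, so $\omega(W)$ is the largest of their growth rates. Apply Theorem \ref{B} to a component attaining the maximum. The reflection group of a hyperbolic Coxeter polyhedron of finite volume has finite rank and contains a non-abelian free group, so its growth rate is larger than $1$.
\end{proof}

\begin{rem}
The assertion on $\omega_\rd$ does not extend to affine groups. The Cayley graph of type $\tilde A_2$ is the honeycomb. Its long geodesics run in one of six sectors, inside which a step with two choices alternates with a forced step. Hence $\omega_\rd=\sqrt2$, which is not a Perron number.
\end{rem}

\begin{exa}\label{example}
Let $n=3$, $m_{s_1s_2}=2$ and $m_{s_1s_3}=m_{s_2s_3}=\infty$. Cone types are determined by descent sets, and $\CC$ consists of the four cone types other than $T(1)$. The paths of first return to $T(s_3)$ are labelled $s_1s_3$, $s_2s_3$, $s_1s_2s_3$ and $s_2s_1s_3$. Their element weights are $1,1,\frac12,\frac12$. So $\omega=(1+\sqrt5)/2$ is the positive root of $x^3-2x-1$, and $\omega_\rd\approx1.769$ is the positive root of $x^3-2x-2$. Table \ref{table} lists the first values.
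\end{exa}

\begin{table}[h]
\centering
\begin{tabular}{|c||c|c|c|c|c|c|c|c|}\hline
$m$&0&1&2&3&4&5&6&7\\\hline\hline
$a_m$&1&3&5&8&13&21&34&55\\\hline
$r_m$&1&3&6&10&18&32&56&100\\\hline
\end{tabular}
\caption{Elements and reduced words in Example \ref{example}.}\label{table}
\end{table}

\section{Enumeration of pattern-avoiding elements}\label{sec:avoid}

In this last section we prove Theorems \ref{C} and \ref{D}. Throughout, $A$ is the matrix of the element weighting.

\begin{proof}[Proof of Theorem \ref{C}]
No element avoids $1$, so assume $q=\ell(v)\geq1$, and fix a reduced word $\underline v$ for $v$. Let $\tilde A_{T,T'}$ be the total weight of the paths of length $q$ from $T$ to $T'$ whose label is not $\underline v$. Then $0\leq\tilde A\leq A^q$ entrywise, and $\tilde A$ is block triangular.

By Lemma \ref{extension}(2), the word $\underline v$ labels a path inside $\CC$. Hence $\tilde A_\CC\neq A_\CC^q$. The matrix $A_\CC^q$ is irreducible, because $A_\CC$ is primitive. So the spectral radius of $\tilde A_\CC$ is smaller than $\omega^q$. The same holds for $\tilde A_{\mathrm{out}}\leq A_{\mathrm{out}}^q$, by Lemmas \ref{PF} and \ref{upper}. Choose $\eta<\omega$ such that $\eta^q$ exceeds the spectral radius of $\tilde A$.

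If $w$ avoids $v$, then no reduced word of $w$ has $\underline v$ as a factor. Cut these words into blocks of $q$ letters, leaving a remainder of fewer than $q$ letters. By Lemma \ref{weights}, the number of $v$-avoiding elements of length $m$ is at most a constant times the sum of the entries of $\tilde A^{\lfloor m/q\rfloor}$. This is $O(\eta^m)$.
\end{proof}

\begin{rem}
If $3\leq m_{st}<\infty$, then fully commutative elements avoid the longest element of $\langle s,t\rangle$. So in that case they form an exponentially small proportion of the elements of length $m$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{D}]
Here only $W'$ is assumed irreducible. We use Tits' solution of the word problem \cite[Theorem 3.3.1]{BB} to embed $W$ in $W'$ as a set, as in \cite{Te}.

A word which is reduced for $W$ has no alternating factor $sts\cdots$ longer than $m_{st}$. So any braid move of $W'$ that applies to it has $m'_{st}=m_{st}$, and is a braid move of $W$. Consequently, such a word is reduced for $W'$, and all the reduced words of the element of $W'$ that it represents are reduced words of one and the same element of $W$. Choosing a reduced word for each element of $W$, we obtain a length-preserving injection $W\to W'$.

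If $S\neq S'$, let $v$ be an element of $S'\setminus S$. Otherwise choose $s,t$ with $m_{st}<m'_{st}$, and let $v\in W'$ be represented by the alternating word $sts\cdots$ of length $m_{st}+1$, which is reduced for $W'$. In both cases, an element of $W'$ containing $v$ has a reduced word that is not a reduced word for $W$. Hence the image of the injection consists of $v$-avoiding elements, and Theorem \ref{C} gives $\omega(W)<\omega(W')$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGP} S. Al Harbat, C. Gonz\'alez and D. Plaza, \emph{Type $\tilde C$ Temperley--Lieb algebra quotients and Catalan combinatorics}, arXiv:1904.08351.

\bibitem{BB} A. Bj\"orner and F. Brenti, \emph{Combinatorics of Coxeter groups}, Graduate Texts in Mathematics 231, Springer, 2005.

\bibitem{BY} N. Bredon and T. Yukita, \emph{Coxeter systems with 2-dimensional Davis complexes, growth rates and Perron numbers}, Algebr. Geom. Topol. 24 (2024).

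\bibitem{BH} B. Brink and R. B. Howlett, \emph{A finiteness property and an automatic structure for Coxeter groups}, Math. Ann. 296 (1993).

\bibitem{CW} J. W. Cannon and P. Wagreich, \emph{Growth functions of surface groups}, Math. Ann. 293 (1992).

\bibitem{Ca} P.-E. Caprace, \emph{Conjugacy of 2-spherical subgroups of Coxeter groups and parallel walls}, Algebr. Geom. Topol. 6 (2006).

\bibitem{CF} P.-E. Caprace and K. Fujiwara, \emph{Rank-one isometries of buildings and quasi-morphisms of Kac--Moody groups}, Geom. Funct. Anal. 19 (2010).

\bibitem{CG} L. Ciobanu and A. Genevois, \emph{Contracting elements and conjugacy growth in Coxeter groups, graph products, and further groups}, preprint, 2025.

\bibitem{dlH} P. de la Harpe, \emph{Groupes de Coxeter infinis non affines}, Exposition. Math. 5 (1987).

\bibitem{Fa} P. Fatou, \emph{S\'eries trigonom\'etriques et s\'eries de Taylor}, Acta Math. 30 (1906).

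\bibitem{Fl} W. J. Floyd, \emph{Growth of planar Coxeter groups, P.V. numbers, and Salem numbers}, Math. Ann. 293 (1992).

\bibitem{GMP} L. Gilch, S. M\"uller and J. Parkinson, \emph{Limit theorems for random walks on Fuchsian buildings and Kac--Moody groups}, Groups Geom. Dyn. 11 (2017).

\bibitem{Hu} J. E. Humphreys, \emph{Reflection groups and Coxeter groups}, Cambridge University Press, 1990.

\bibitem{KP} R. Kellerhals and G. Perren, \emph{On the growth of cocompact hyperbolic Coxeter groups}, European J. Combin. 32 (2011).

\bibitem{KT1} A. Kolpakov and A. Talambutsa, \emph{Spherical and geodesic growth rates of right-angled Coxeter and Artin groups are Perron numbers}, Discrete Math. 343 (2020).

\bibitem{KT2} A. Kolpakov and A. Talambutsa, \emph{Growth rates of Coxeter groups and Perron numbers}, Int. Math. Res. Not. IMRN (2022).

\bibitem{Kr} D. Krammer, \emph{The conjugacy problem for Coxeter groups}, Groups Geom. Dyn. 3 (2009).

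\bibitem{Le} C. Lech, \emph{A note on recurring series}, Ark. Mat. 2 (1953).

\bibitem{Pa} W. Parry, \emph{Growth series of Coxeter groups and Salem numbers}, J. Algebra 154 (1993).

\bibitem{Se} E. Seneta, \emph{Non-negative matrices and Markov chains}, second edition, Springer, 1981.

\bibitem{Sp} D. E. Speyer, \emph{Powers of Coxeter elements in infinite groups are reduced}, Proc. Amer. Math. Soc. 137 (2009).

\bibitem{St} R. Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. 80 (1968).

\bibitem{Te} T. Terragni, \emph{On the growth of a Coxeter group}, Groups Geom. Dyn. 10 (2016).

\bibitem{Ya} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. IMRN (2019).

\bibitem{Yu} T. Yukita, \emph{Growth rates of 3-dimensional hyperbolic Coxeter groups are Perron numbers}, Canad. Math. Bull. 61 (2018).

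\end{thebibliography}

\end{document}
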